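\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\arabic*.}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\AT}{\mathcal{AT}}
\newcommand{\MS}{\mathcal{MS}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
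\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp interface limits for the Ambrosio-Tortorelli functional]
{Sharp Interface Limits of Critical Points and Gradient Flows of the Ambrosio-Tortorelli Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we identify the limits of critical points and gradient flows of the Ambrosio-Tortorelli functional in every dimension, without assuming that the phase field energy converges to the area of the jump set. If the limit satisfies the natural Neumann condition on its jump set, then the phase field energy concentrates on a rectifiable set with integer multiplicity, and this set is stationary for the Mumford-Shah functional or moves by its gradient flow. For piecewise constant initial images, a potential with a smooth maximum and a very small residual stiffness, no condition on the limit is needed. In this case the flow converges to a multiphase mean curvature flow in the sense of Brakke, for all times and any number of phases. An example shows that the stationarity is lost for phase fields of bounded variation.
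\end{abstract}

\maketitle

\section{Introduction}

D. Mumford and J. Shah proposed in \cite{MumSha} to segment an image on a domain $\Om\subset\R^n$ by minimizing an energy whose principal part is
\[
 \MS(u)=\int_\Om|\nabla u|^2\,\dd x+\HH^{n-1}(S_u),
\]
where $S_u$ is the discontinuity set of $u$. The same energy describes brittle fracture in antiplane shear (see \cite{FraMar}). For functions with finitely many values it reduces to the interface area of a partition.

In computations $\MS$ is usually replaced by the functional of L. Ambrosio and V.~M. Tortorelli \cite{AmbTor},
\begin{equation}\label{AT}
 \AT_\eps(u,v)=\int_\Om(\eta+v^2)|\nabla u|^2\,\dd x
 +\int_\Om\eps|\nabla v|^2+\frac{W(v)}{\eps}\,\dd x ,
\end{equation}
where $0<\eta\ll\eps$ and, classically, $W(v)=\frac14(1-v)^2$. We call the two integrals the elastic energy and the phase field energy. S. Belz and K. Bredies introduced in \cite{BelBre} a variant with a phase field $v$ of bounded variation and compared the two models numerically. Both are justified by $\Gamma$-convergence, which is a statement about global minimizers. The functionals are not convex, however, and descent methods such as the one in \cite{BelBre} only find critical points. One therefore needs to know what critical points, and the descent itself, converge to as $\eps\to0$.

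We treat both questions by means of the gradient flow
\begin{equation}\label{flow}
 \begin{aligned}
 (\eta+v^2)\,\partial_tu&=\diver\bigl((\eta+v^2)\nabla u\bigr),\\
 \eps\,\partial_tv&=\eps\Delta v-v|\nabla u|^2-\frac{W'(v)}{2\eps},
 \end{aligned}
\end{equation}
whose time-independent solutions are the critical points of $\AT_\eps$. The weight in front of $\partial_tu$ allows discontinuities to move. Without it, $\partial_tu$ would be bounded in $L^2$, which excludes moving jumps in the limit. Unweighted flows are studied in \cite{FenPro,Rak} and, with irreversibility, in \cite{BabMil}.

In one dimension the limits of critical points were determined in \cite{FraLeSer,Le}. In higher dimensions J.-F. Babadjian, V. Millot and R. Rodiac \cite{BabMilRod} proved that the limit $u$ is stationary for $\MS$, provided that $\AT_\eps(u_\eps,v_\eps)\to\MS(u)$. In the plane, J.-F. Babadjian, M. Rakovsky and R. Rodiac \cite{BabRakRod} need only that the phase field energy converges to the length of the jump set. Both hypotheses exclude multiple interfaces, and interfaces across which $u$ does not jump. For the scalar Allen-Cahn equation no such hypothesis is needed. Critical points converge to stationary integral varifolds \cite{HutTon}, and gradient flows converge to integral Brakke flows \cite{Ilm,Ton}. For more than two phases the situation is different. The convergence of vectorial Allen-Cahn equations to multiphase mean curvature flow has been shown under an assumption of energy convergence \cite{LauSim}, or as long as a smooth flow exists \cite{FisMar}; for planar systems see also \cite{Bet,DaiFuWanWan}. Multiphase Brakke flows were constructed by other means in \cite{KimTon,StuTon}.

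In this paper we prove the counterpart of the theorems in \cite{HutTon,Ilm,Ton} for \eqref{flow}, in every dimension. The phase field energy is only assumed to be bounded. Our one requirement is a weak Neumann condition for the limit $u$, which every critical point of $\MS$ has to satisfy. We then obtain equipartition of the phase field energy, a rectifiable limit interface with integer multiplicity, and the law that its velocity is the mean curvature plus the jump of $|\nabla u|^2$ (Theorem~\ref{main}). For piecewise constant initial images we verify the Neumann condition, if $W'(0)=0$ and $\eta$ is exponentially small. This gives a phase field approximation of multiphase mean curvature flow which converges through all singularities without any assumption on the limit (Theorem~\ref{partitions}). We are not aware of an earlier result of this kind in arbitrary dimension.

The proofs for the Allen-Cahn equation rest on monotonicity formulas, which the elastic term destroys. We use two other tools. First, \eqref{flow} is a harmonic map flow with potential into a surface of negative curvature. An analogy with harmonic maps was already used for the regularity theory in \cite{BabMilRod}. The sign of the curvature yields estimates uniform in $\eps$, by the method of \cite{EelSam}, and an asymptotic form of the inequality of L. Modica \cite{Mod}. Second, we construct convex test functions with bounded Hessian which detect arbitrary sets of small measure (Lemma~\ref{convex}). They show that positive tensor fields cannot concentrate, even if their divergence is controlled only up to the divergence of an $L^1$-compact field. This is related to the compensated integrability of \cite{Ser} and to the structure theorem of \cite{DePRin}. The use of projections for the integrality goes back to \cite{All}; see also \cite{DePDeRGhi}.

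We do not settle whether the Neumann condition holds for every limit, a question raised in \cite{BabMilRod,BabRakRod}. Our results are interior results, and we do not include a fidelity term.

Section~\ref{prelim} fixes the notation and recalls known facts. Section~\ref{results} contains the main result and its consequences, and Section~\ref{proof} its proof. In Section~\ref{comparison} we compare with the model of \cite{BelBre}. Three auxiliary lemmas are proved in the appendix.

\section{Preliminaries and Notation}\label{prelim}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, $I$ for the identity matrix and $s^\pm=\max\{\pm s,0\}$. The constants $C,c>0$ may change from line to line. They never depend on $\eps$ or $\eta$. Subsequences are not relabeled.

\subsection{Measure theory}
Functions are identified with the measures that have them as Lebesgue densities. We use the Besicovitch differentiation theorem and the following facts (see \cite{AmbFusPal,Mat}). The set where a Radon measure has positive upper $(n-1)$-dimensional density is $\sigma$-finite for $\HH^{n-1}$. A purely unrectifiable set of finite $\HH^{n-1}$-measure projects to a null set on almost every hyperplane (Besicovitch-Federer). If $K$ is countably $\HH^{n-1}$-rectifiable, then $P_K$ denotes the projection onto its approximate tangent plane, and $\diver^KX=P_K:\nabla X$. We call a Radon measure \emph{integral} if it has the form $\theta\HH^{n-1}\llcorner K$ with such a set $K$ and $\theta\colon K\to\N$.

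\subsection{Functions of bounded variation}
For $\BV$ and $\SBV$ we refer to \cite{AmbFusPal}. For $u\in\SBV$, the symbol $\nabla u$ always denotes the approximate gradient. The following statement is the compactness and lower bound part of the Ambrosio-Tortorelli theorem (see \cite{AmbTor,Bra,BabRakRod}).

\begin{proposition}\label{compact}
Let $\Om$ be bounded and open, of any dimension, and let $W$ satisfy \ref{A1} below. Let $\eps_k,\eta_k\to0$, $0\le v_k\le1$, and let $\|u_k\|_\infty$ and $\AT_{\eps_k}(u_k,v_k)$ be bounded. Then, for a subsequence, $(u_k,v_k)\to(u,1)$ in $L^2$ with $u\in\SBV(\Om)$, and $(\eta_k+v_k^2)^{1/2}\nabla u_k\wto\nabla u$ in $L^2$. Moreover, $\MS(u)\le\liminf_k\AT_{\eps_k}(u_k,v_k)$ on every open subset of $\Om$.
\end{proposition}

\subsection{Local identities}
For a smooth solution of \eqref{flow} we set $a=\eta+v^2$ and
\begin{align*}
 e&=a|\nabla u|^2, & p&=\eps|\nabla v|^2+W(v)/\eps,\\
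 \xi&=\eps|\nabla v|^2-W(v)/\eps, & D&=a(\partial_tu)^2+\eps(\partial_tv)^2,\\
 A&=2\eps\bigl(|\nabla v|^2I-\nabla v\otimes\nabla v\bigr), &
 E&=eI-2a\nabla u\otimes\nabla u,
\end{align*}
as well as $F=2a\,\partial_tu\nabla u+2\eps\,\partial_tv\nabla v$. Note that $A\ge0$, $2\eps|\nabla v|^2=p+\xi$ and $|F|^2\le4(e+p)D$. Differentiation gives
\begin{align}
 \diver(A-\xi I+E)&=-F,\label{stress}\\
 \partial_t(e+p)&=\diver F-2D.\label{energy}
\end{align}

\subsection{Harmonic maps}\label{harmonic}
Let $\Sigma_\eta$ be the plane with the metric $\dd v^2+(\eta+v^2)\,\dd u^2$. It is complete and has Gauss curvature $-\eta/(\eta+v^2)^2<0$. Hence the distance $d$ from any point satisfies $\Hess(d^2/2)\ge I$. The Hessian of a function $f(v,u)$ is
\begin{equation}\label{hess}
 \Hess f=f_{vv}\,\dd v^2+2\Bigl(f_{vu}-\frac va f_u\Bigr)\dd v\,\dd u+(f_{uu}+vf_v)\,\dd u^2 .
\end{equation}
A map $\Psi=(v,u)$ into $\Sigma_\eta$ has the energy density $|\dd\Psi|^2=|\nabla v|^2+a|\nabla u|^2$ and the tension field
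\[
 \tau=\bigl(\Delta v-v|\nabla u|^2\bigr)\partial_v+a^{-1}\diver(a\nabla u)\,\partial_u .
\]
Put $U=W(v)/2$, $\sigma=\tau-\nabla U$ and $q=|\dd\Psi|^2-W(v)$. The Bochner formula \cite{EelSam} and the sign of the curvature give $\frac12\Delta|\dd\Psi|^2\ge\diver\langle\tau,\dd\Psi\rangle-|\tau|^2$. Since $\diver\langle\nabla U,\dd\Psi\rangle=\Delta(U\circ\Psi)$, this means
\begin{equation}\label{bochner}
 \Delta q\ge2\diver\langle\sigma,\dd\Psi\rangle-2|\tau|^2 .
\end{equation}
In the \emph{rescaled variables} $x/\eps$, $t/\eps^2$, $u/\sqrt\eps$, the system \eqref{flow} reads $\partial_t\Psi=\sigma$. In that case $\partial_tq=2\diver\langle\sigma,\dd\Psi\rangle-2\langle\sigma,\tau+\nabla U\rangle$, and \eqref{bochner} becomes
\begin{equation}\label{bochner2}
 (\partial_t-\Delta)q\le2|\nabla U|^2\le C .
\end{equation}

\section{Main Result}\label{results}

We first collect our standing assumptions.

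\begin{assumption}\label{assumptions}
Let $n\ge2$, let $\Om$ be a bounded open subset of $\R^n$ or a flat torus, and let $\Om_T=\Om\times(0,T)$. Assume the following for some $M>0$.
\begin{enumerate}[label={[A\arabic*]}]
\item\label{A1} $W\in C^\infty([0,1])$ satisfies $W(1)=W'(1)=0<W''(1)$, $W'<0$ on $(0,1)$, and $4\int_0^1\sqrt W\,\dd s=1$.
\item $\eps_k,\eta_k>0$ satisfy $\eps_k\to0$ and $\eta_k/\eps_k\to0$.
\item $(u_k,v_k)$ is a smooth solution of \eqref{flow} in $\Om_T$ with $\eps=\eps_k$ and $\eta=\eta_k$, such that $0\le v_k\le1$ and $|u_k|\le M$.
\item\label{A4} $\int_\Om(e_k+p_k)(t)\,\dd x\le M$ for all $t$, and $\int_{\Om_T}D_k\,\dd x\,\dd t\le M$.
\end{enumerate}
\end{assumption}

Examples for \ref{A1} are $\frac14(1-v)^2$ and $\frac9{64}(1-v^2)^2$. Under the usual time-independent boundary conditions, \ref{A4} follows from \eqref{energy} and a bound on the initial energy. We apply Proposition~\ref{compact} in space-time and fix a subsequence such that $u_k\to u\in\SBV(\Om_T)$ in $L^2$ and
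\begin{equation}\label{weak}
 \sqrt{a_k}\,\nabla u_k\wto\nabla u,\qquad \sqrt{a_k}\,\partial_tu_k\wto\dot u\qquad\text{in }L^2(\Om_T),
\end{equation}
where $(\nabla u,\dot u)$ is the approximate gradient of $u$. As $\sqrt{a_k}\to1$ in $L^2$, the heat equation $\dot u=\diver\nabla u$ holds in the sense of distributions. The \emph{Neumann condition} asks that it may be tested with the discontinuous functions $\varphi u$:
\begin{equation}\label{N}
 \int_{\Om_T}\nabla u\cdot\nabla(\varphi u)+\dot u\,\varphi u\,\dd x\,\dd t=0
 \quad\text{for all }\varphi\in C_c^\infty(\Om_T).\tag{N}
\end{equation}
If $u$ and $S_u$ are piecewise smooth, this says that the normal derivative of $u$ vanishes where $u$ jumps.

\begin{theorem}\label{main}
Let Assumption~\ref{assumptions} hold. Then \eqref{N} is equivalent to the strong convergence $\sqrt{a_k}\nabla u_k\to\nabla u$ in $L^2_\loc(\Om_T)$. If it holds, then there are a subsequence, Radon measures $\mu_t$ on $\Om$ and a vector field $h\in L^2(\mu_t\otimes\dd t)$ with the following properties.
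\begin{enumerate}
\item $\xi_k\to0$ in $L^1_\loc(\Om_T)$.
\item For a.e.\ $t$ we have $p_k(t)\overset{*}{\wto}\mu_t$, and $\mu_t=\theta_t\HH^{n-1}\llcorner K_t$ is integral with $\HH^{n-1}(S_{u(t)}\setminus K_t)=0$.
\item For a.e.\ $t$ and all $X\in C_c^1(\Om;\R^n)$,
\begin{multline}\label{law}
 \int_\Om\bigl(|\nabla u|^2I-2\nabla u\otimes\nabla u\bigr):\nabla X-2\dot u\,\nabla u\cdot X\,\dd x\\
 +\int_\Om\diver^{K_t}X+h\cdot X\,\dd\mu_t=0 .
\end{multline}
\item The measures $\mathcal E_t=|\nabla u(t)|^2\LL^n+\mu_t$ satisfy, for a.e.\ $t_1<t_2$ and all nonnegative $\varphi\in C^1_c(\Om\times[0,T])$,
\begin{multline}\label{brakke}
 \int\varphi\,\dd\mathcal E_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Bigl(\int\partial_t\varphi\,\dd\mathcal E_t
 +\int h\cdot\nabla\varphi-\varphi|h|^2\,\dd\mu_t\\
 -2\int\dot u\,\nabla u\cdot\nabla\varphi+\varphi\dot u^2\,\dd x\Bigr)\dd t .
\end{multline}
\end{enumerate}
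\end{theorem}

For a smooth interface of multiplicity one, \eqref{law} says that $h$ is the mean curvature vector plus the jump of $|\nabla u|^2$ times the normal. Inequality \eqref{brakke} is Brakke's way \cite{Bra78} of saying that $h$ is the velocity. If $\nabla u$ and $\dot u$ vanish, then 2.--4.\ state that $(\mu_t)$ is an \emph{integral Brakke flow}.

For critical points we obtain the following.

\begin{corollary}\label{critical}
Let Assumption~\ref{assumptions} hold with $(u_k,v_k)$ independent of $t$. Suppose that one of the following conditions is satisfied:
\begin{enumerate}[label=(\alph*)]
\item $\int_\Om\nabla u\cdot\nabla(\varphi u)\,\dd x=0$ for all $\varphi\in C_c^\infty(\Om)$;
\item $\int_\Om e_k\,\dd x\to\int_\Om|\nabla u|^2\,\dd x$;
\item $u\in H^1(\Om)$, or $u$ takes only finitely many values.
\end{enumerate}
Then $\xi_k\to0$ in $L^1_\loc(\Om)$ and, for a subsequence, $p_k\overset{*}{\wto}\theta\HH^{n-1}\llcorner K$. This measure is integral, $\HH^{n-1}(S_u\setminus K)=0$, and for all $X\in C_c^1(\Om;\R^n)$
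\[
 \int_\Om\bigl(|\nabla u|^2I-2\nabla u\otimes\nabla u\bigr):\nabla X\,\dd x+\int_K\theta\diver^KX\,\dd\HH^{n-1}=0 .
\]
In case (c) the first integral vanishes, so that $(K,\theta)$ is a stationary integral varifold.
\end{corollary}

\begin{proof}
Here $\dot u=0$, and $h=0$ by its definition in \eqref{defh} below. Condition (a) is \eqref{N}, and (b) implies the strong convergence by \eqref{weak}. In case (c), $u$ is harmonic or $\nabla u=0$. Hence (a) holds and $|\nabla u|^2I-2\nabla u\otimes\nabla u$ is divergence free.
\end{proof}

Condition (a) says that $s\mapsto\MS(u+s\varphi u)$ is stationary at $s=0$. It is thus necessary for $u$ to be a critical point of $\MS$. The corollary shows that this part of the criticality implies the stationarity under deformations of the domain, up to integer multiplicities.

We next turn to piecewise constant images, where only the initial data are restricted.

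\begin{theorem}\label{partitions}
Let $\Om$ be a flat torus, let $W$ satisfy \ref{A1} and $W'(0)=0$, and let $\eps_k\to0$ and $0<\eta_k\le\exp(-\eps_k^{-3})$. Fix real numbers $c_1<\dots<c_N$. Consider smooth initial data with $0\le v_k\le1$, $c_1\le u_k\le c_N$ and
\[
 \int_\Om e_k+p_k\,\dd x\le M,\qquad e_k+p_k\le\frac M{\eps_k},\qquad
 u_k\in\{c_1,\dots,c_N\}\text{ on }\{v_k\ge\eta_k^{1/4}\}.
\]
Then \eqref{flow} has smooth solutions for all $t\ge0$. For a subsequence and every $t\ge0$,
\[
 (e_k+p_k)(t)\overset{*}{\wto}\mu_t,\qquad u_k(t)\to\sum_ic_i\chi_i(t)\quad\text{in }L^1(\Om),
\]
where the $\chi_i(t)$ are the indicator functions of a partition of $\Om$. Moreover:
\begin{enumerate}
\item $(\mu_t)$ is an integral Brakke flow with mean curvature $h$, and \eqref{brakke} holds for all $0\le t_1<t_2$;
\item $\frac12\sum_i|\D\chi_i(t)|\le\mu_t$ and $\|\chi_i(t)-\chi_i(s)\|_{L^1}\le C|t-s|^{1/2}$ for all $s,t\ge0$;
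\item the phases move with velocity $h$, that is, $\partial_t\chi_i+h\cdot\D\chi_i=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The maximum principle preserves the bounds on $u_k$ and $v_k$. By \eqref{bochner2} it also bounds the gradients on finite time intervals, so the solutions are global. Assumption~\ref{assumptions} holds for every $T$ by \eqref{energy}. We have $e_k+p_k\le C/\eps_k$ for all times, by \eqref{bochner2} for $t\le4\eps_k^2$ and by Proposition~\ref{gradient} afterwards.

We first show that no new values of $u$ appear. We drop the index $k$ and use the rescaled variables, in which $|\dd\Psi|\le C$. Let $\vartheta(u)$ be the distance from $u$ to $\{c_i/\sqrt\eps\}_i$, and let
\[
 s(u)=\sin^2\min\{\vartheta(u),\pi/2\},\qquad Y=a\,s(u).
\]
For small $\eps$ the function $s$ is of class $C^{1,1}$. By \eqref{hess}, the Hessian of $Y$ in the orthonormal frame $(\partial_v,a^{-1/2}\partial_u)$ is
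\[
 \begin{pmatrix}2s&\sqrt\kappa\,s'\\ \sqrt\kappa\,s'&s''+2\kappa s\end{pmatrix},\qquad\kappa=\frac{v^2}a=1-\frac\eta a .
\]
For $\kappa=1$ this matrix is positive semidefinite: it has rank one if $\vartheta<\pi/2$ and equals $2I$ if $\vartheta>\pi/2$. Hence $\Hess Y\ge-C\eta/a$. As $|W'(v)|\le Cv$, the function $Y\circ\Psi$ satisfies almost everywhere
\[
 (\partial_t-\Delta)Y=-\Hess Y(\dd\Psi,\dd\Psi)-v\,s\,W'(v)\le C\eta/a+CY .
\]
Where $Y\ge\sqrt\eta$ we have $a\ge\sqrt\eta$, so the right hand side is at most $CY$ there. Initially $Y\le2\sqrt\eta$. The weak maximum principle gives, up to the original time $T$ and for small $\eps$,
\[
 Y\le2\sqrt\eta\,\exp(CT/\eps^2)\le\eta^{1/4}.
\]
In the original variables this yields
\begin{equation}\label{labels}
 \dist\bigl(u,\{c_1,\dots,c_N\}\bigr)\le\sqrt\eps\quad\text{on }\{v\ge\eta^{1/16}\}.
\end{equation}
The limit of $u_k$ thus takes finitely many values. Its approximate gradient vanishes, \eqref{N} holds, and Theorem~\ref{main} applies. The last part of its proof gives the convergence of $(e_k+p_k)(t)$ and \eqref{brakke} for all times. This proves 1.

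Let $\Phi(v)=2\int_0^v\sqrt W\,\dd s$, so that $\Phi(1)=\frac12$. Let $\psi_i$ be equal to $(\Phi(v)-\Phi(\eta^{1/16}))^+$ where $|u-c_i|\le\sqrt\eps$, and zero elsewhere. By \eqref{labels} these functions are Lipschitz continuous, their sum is $(\Phi(v)-\Phi(\eta^{1/16}))^+$, and
\[
 \sum_i|\nabla\psi_i|\le p,\qquad\sum_i|\partial_t\psi_i|\le2\sqrt{pD}.
\]
They are therefore bounded in $L^\infty(0,T;\BV)$ and in $C^{1/2}([0,T];L^1)$. Since $v_k(t)\to1$ in measure, a subsequence converges for every $t$ to $\frac12\chi_i(t)$, where the $\chi_i(t)$ form a partition. This gives the convergence of $u_k(t)$ and 2. It also shows that the space-time measure $|\D_{x,t}\chi_i|$ is absolutely continuous with respect to $\mu=\mu_t\otimes\dd t$.

For 3.\ we argue as in \cite{MugRog,StuTon}. By \eqref{energy} and \eqref{defh}, the distribution $m=\partial_t\mu+\diver(h\mu)$ is a finite measure. For $|\D_{x,t}\chi_i|$-a.e.\ point $z$ the following holds: $z$ lies in the reduced boundary of $\{\chi_i=1\}$, it is a Lebesgue point with respect to $\mu$ of $h$ and of the density $\dd|\D_{x,t}\chi_i|/\dd\mu$, this density is positive at $z$, and $|m|(B_r(z))\le C\mu(B_r(z))$ for small $r$. At such a point $\mu$ blows up to a positive multiple of $\HH^n$ on the tangent plane of the reduced boundary, while $m$ is of lower order. The blow-up is thus invariant in the direction $(h(z),1)$. Hence this direction is tangential, which is 3.
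\end{proof}

\begin{remark}
Every polyhedral partition with interface $\Gamma$ has admissible initial data with $\mu_0=\HH^{n-1}\llcorner\Gamma$. Let $V'=\sqrt{W(V)}$, $V(0)=0$, and set $v=V((\dist(\cdot,\Gamma)-\sqrt\eta)^+/\eps)$. Let $u=c_i$ in the $i$-th phase outside the $\sqrt\eta$-neighborhood of $\Gamma$, extend $u$ with $|\nabla u|\le C/\sqrt\eta$, and mollify both functions at scale $\eta$. By 2.\ and 3., the limit flow attains this partition at $t=0$ and cannot vanish suddenly. It has the properties of the generalized $\BV$ flows of \cite{StuTon}.
\end{remark}

\section{Proof of Theorem~\ref{main}}\label{proof}

The proof starts with a pointwise bound. We then fix a time and show, in this order, the equipartition of the energy, the rectifiability and the integrality. The passage to the limit in time comes last. We omit the index $k$ where no confusion is possible.

\begin{proposition}\label{gradient}
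If $\overline{B_{2\eps}(x)}\times[t-4\eps^2,t]\subset\Om_T$ and $\eta\le\eps\le1$, then $(e+p)(x,t)\le C/\eps$.
\end{proposition}

\begin{proof}
We use the rescaled variables. Let $d$ be the distance in $\Sigma_\eta$ from $(0,0)$. Going first to $v=0$ and then along that line, we see that $d\circ\Psi\le1+M\sqrt{\eta/\eps}\le C$. By Section~\ref{harmonic},
\[
 (\Delta-\partial_t)\tfrac12(d\circ\Psi)^2\ge|\dd\Psi|^2-(d\circ\Psi)|\nabla U|\ge|\dd\Psi|^2-C .
\]
Testing with a cutoff function bounds the integral of $|\dd\Psi|^2$ over $B_{3/2}\times(-2,0)$. The mean value inequality for \eqref{bochner2} then bounds $q(0,0)$.
\end{proof}

Up to and including Proposition~\ref{integral} we consider a fixed time $t\in(0,T)$ and a subsequence along which
\begin{equation}\label{slice}
 \int_\Om D_k\,\dd x\le C,\qquad\sqrt{a_k}\,\nabla u_k\text{ converges in }L^2_\loc(\Om).
\end{equation}
Then $F_k$ is bounded in $L^1$, $e_k$ is locally equi-integrable, and $E_k$ converges in $L^1_\loc$ to some $E_\infty$. We may assume that $p_k\overset{*}{\wto}\mu$. All arguments take place in compact subsets of $\Om$, where $|\nabla v|\le C/\eps$. This bound implies
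\begin{equation}\label{quantum}
 \int_{B_\eps(x)}p\,\dd y\ge c_\delta\,\eps^{n-1}\quad\text{if }v(x)\le1-\delta .
\end{equation}
Hence $\{v\le1-\delta\}\cap B_r(x)$ is covered by at most $C_\delta\eps^{1-n}\int_{B_{r+\eps}(x)}p\,\dd y$ balls of radius $\eps$, whose centers lie in this set and are $\eps$-separated.

\begin{lemma}\label{tails}
For $\zeta\in C_c^1(\Om)$ and small $\delta>0$ we have
\[
 \limsup_{k\to\infty}\int\zeta^2\bigl(\eps|\nabla v|^2\one_{\{v<\delta\}}+p\,\one_{\{v>1-\delta\}}\bigr)\,\dd x\le C\delta .
\]
\end{lemma}

\begin{proof}
Let $g$ be a Lipschitz function on $[0,1]$. We test the equation for $v$ with $\zeta^2g(v)$. Since $\eps\int|\nabla v|+\eps\int|\partial_tv|\to0$, we get
\begin{equation}\label{test}
 \int\zeta^2\Bigl(-g'(v)\,\eps|\nabla v|^2+g(v)\frac{|W'(v)|}{2\eps}\Bigr)\dd x=\int\zeta^2g(v)\,v|\nabla u|^2\,\dd x+o(1).
\end{equation}
For $g=(\frac34-v)^+$ the left hand side is at most $C\int p$. As $v|\nabla u|^2\le2e$ on $\{v\ge\frac12\}$, it follows that $\int\zeta^2v|\nabla u|^2\le C$. Now take $g=(\delta-v)^+$ and $g=\min\{1-v,\delta\}$ in \eqref{test}, and use that $W\le C(1-v)|W'|$ near $v=1$.
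\end{proof}

\begin{proposition}\label{equi}
We have $\xi_k\to0$ in $L^1_\loc(\Om)$.
\end{proposition}

\begin{proof}
Since $|\xi|\le p$, Lemma~\ref{tails} allows us to restrict to $O_k=\{v_k<1-\delta\}\cap B$, for a fixed $\delta$ and a small ball $B$. We cover $O_k$ as above by at most $C\eps^{1-n}$ balls $B_\eps(x_i)$. In particular, $\LL^n(O_k)\to0$.

Suppose that $\int_{O_k}\xi^+\ge c$ along a subsequence. By Proposition~\ref{gradient}, at least $c\,\eps^{1-n}$ of the balls satisfy $\int_{B_\eps(x_i)}\xi^+\ge c\,\eps^{n-1}$. For each $R$ the balls $B_{R\eps}(x_i)$ have bounded overlap, and the volume of their union tends to zero. By \eqref{slice},
\[
 \sum_i\int_{B_{R\eps}(x_i)}e+\eps^2D\,\dd x\to0 .
\]
We can thus choose for each $k$ a center $x$ such that
\[
 \eps^{1-n}\int_{B_\eps(x)}\xi^+\,\dd y\ge c,\qquad
 \eps^{1-n}\int_{B_{R\eps}(x)}e+\eps^2D\,\dd y\to0\quad\text{for every }R.
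\]
In the rescaled variables around $x$, the second integral is $\int_{B_R}a|\nabla u|^2+|\sigma|^2$, and the first is $\int_{B_1}(|\nabla v|^2-W(v))^+$. This contradicts Lemma~\ref{modica}. Hence $\xi_k^+\to0$ in $L^1_\loc$.

We now write \eqref{stress} as
\[
 \diver\bigl((A+\xi^-I)+(E-\xi^+I)\bigr)=-F .
\]
The field $E-\xi^+I$ converges in $L^1_\loc$, and $A+\xi^-I\ge\xi^-I$. Lemma~\ref{concentration} with $L=\R^n$ gives $\int_{O_k}\xi^-\to0$.
\end{proof}

Passing to a subsequence, we may assume that $A_k\overset{*}{\wto}A_0\mu$, that $|F_k|\overset{*}{\wto}\lambda$, and that $p_k\one_{\{v_k\notin[\delta,1-\delta]\}}\overset{*}{\wto}\mu^\delta$ for all $\delta\in\{\frac13,\frac14,\dots\}$. The measures $\mu^\delta\le\mu$ decrease to zero as $\delta\to0$, by Lemma~\ref{tails} and Proposition~\ref{equi}. By differentiation of measures, $\mu$-a.e.\ point $x$ has the following properties as $r\to0$:
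\begin{equation}\label{generic}
\begin{gathered}
 \mu(B_r(x))\ge cr^n,\qquad\lambda(B_r(x))\le C\mu(B_r(x)),\qquad
 \lim_{\delta\to0}\lim_{r\to0}\frac{\mu^\delta(B_r(x))}{\mu(B_r(x))}=0,\\
 \int_{B_r(x)}|E_\infty-E_x|\,\dd y=o\bigl(\mu(B_r(x))\bigr)\quad\text{for some constant matrix }E_x .
\end{gathered}
\end{equation}
Here $E_x=E_\infty(x)$ for the absolutely continuous part of $\mu$, and $E_x=0$ for the singular part.

\begin{proposition}\label{rect}
We have $\mu=\theta\HH^{n-1}\llcorner K$ with a countably rectifiable set $K$ and $\theta>0$. Moreover, $A_0=P_K$.
\end{proposition}

\begin{proof}
Let $\omega$ be a unit vector and $\pi_\omega$ the projection onto $\omega^\perp$. For unit vectors $z\perp\omega$ we have
\begin{equation}\label{eigen}
 Az\cdot z=2\eps\bigl(|\nabla v|^2-|\partial_zv|^2\bigr)\ge2\eps|\partial_\omega v|^2 .
\end{equation}
By Lemma~\ref{concentration} with $L=\omega^\perp$, the push-forwards under $\pi_\omega$ of $2\eps|\partial_\omega v|^2$, restricted to a small ball, are equi-integrable. Therefore, the weak limit $\mu_\omega$ of $2\eps|\partial_\omega v|^2$ along any subsequence vanishes on sets whose projection is $\HH^{n-1}$-null. For an orthonormal basis $(\omega_i)$ we have $\mu=\sum_i\mu_{\omega_i}$, by Proposition~\ref{equi}. It follows that $\mu\ll\HH^{n-1}$. By the Besicovitch-Federer theorem and a generic choice of the basis, $\mu$ also vanishes on purely unrectifiable sets of finite $\HH^{n-1}$-measure. For the first assertion it remains to show that $\mu$ has positive upper $(n-1)$-dimensional density almost everywhere.

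Let $x=0$ satisfy \eqref{generic} and suppose that $\mu(B_r)=o(r^{n-1})$. Fix $\delta$ such that $\mu^\delta(B_r)\le\frac12\mu(B_r)$ for small $r$. Since $\mu(B_r)\ge cr^n$, there are radii $r_j\to0$ with $\mu(B_{4r_j})\le C\mu(B_{r_j})$ and $\mu(\partial B_{r_j})=0$. We blow up $B_{2r_j}$ to $B_2$, divide all measures by $\mu(B_{r_j})$, and choose $k=k_j$ sufficiently large. By \eqref{generic} and Proposition~\ref{equi}, the resulting sequences have the following properties in $L^1(B_2)$: $A$ is bounded, while $E-E_x-\xi I$ and $F$ tend to zero. They still satisfy \eqref{stress}.

By the covering after \eqref{quantum}, each projection of $\{v<1-\delta/2\}\cap B_{r_j}$ onto a hyperplane has measure at most $C_\delta\,\mu(B_{4r_j})=o(r_j^{n-1})$. After the blow-up this measure tends to zero. Lemma~\ref{concentration} and \eqref{eigen}, applied to the $n$ coordinate directions, give
\[
 \int_{\{v<1-\delta/2\}\cap B_{r_j}}2\eps|\nabla v|^2\,\dd x=o\bigl(\mu(B_{r_j})\bigr).
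\]
As $\xi_k\to0$, the same holds for $p$. This contradicts the choice of $\delta$.

Finally, let $x$ satisfy \eqref{generic}, and let it be a Lebesgue point of $A_0$ at which $\mu$ has an approximate tangent plane $\nu^\perp$. The blow-up of the limit of \eqref{stress} reads $\diver(A_0(x)\HH^{n-1}\llcorner\nu^\perp)=0$. Hence $A_0(x)\nu=0$. We also know that $0\le A_0\le I$ and that $A_0$ has trace $n-1$. Thus $A_0(x)=I-\nu\otimes\nu$.
\end{proof}

\begin{proposition}\label{integral}
The multiplicity $\theta$ is an integer $\mu$-almost everywhere.
\end{proposition}

\begin{proof}
We begin with a bound on second derivatives. If $\delta/2\le v(x)\le1-\delta/2$, then $\delta/4\le v\le1-\delta/4$ on a ball $B_{c\eps}(x)$ with $c=c(\delta)$. On this ball $|\Delta v|\le C_\delta\eps^{-2}+|\partial_tv|$, by \eqref{flow} and Proposition~\ref{gradient}. The interior $H^2$-estimate gives
\[
 \eps^3\int_{B_{c\eps/2}(x)}|\nabla^2v|^2\,\dd y\le C_\delta\int_{B_{c\eps}(x)}p+\eps^2D\,\dd y .
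\]
Hence every weak limit of $H=\eps^3|\nabla^2v|^2\one_{\{\delta/2\le v\le1-\delta/2\}}$ is at most $C_\delta\mu$.

Let $x$ be a point as at the end of the previous proof, with $\nu$ the last coordinate vector. We write $\theta=\theta(x)$, and $\nabla'$ for the gradient in the first $n-1$ variables $y$. Given $\gamma>0$, fix $\delta<\gamma$ such that $\mu^\delta$ has density less than $\gamma$ with respect to $\mu$ at $x$. We blow up by radii $r_j\to0$, replace $\eps$ by $\eps/r_j$, and take $k=k_j$ sufficiently large. Note that $A\nu\cdot\nu=2\eps|\nabla'v|^2$ and $A_0(x)\nu=0$. We obtain a sequence on $B_2$ with $\eps\to0$, $|\nabla v|\le C/\eps$ and
\begin{gather}
 p\overset{*}{\wto}\theta\HH^{n-1}\llcorner\{x_n=0\},\qquad
 \int_{B_2}|\xi|+\eps|\nabla'v|^2+|E|+|F|\,\dd x\to0,\label{blow1}\\
 \int_{B_2}p\,\one_{\{v\notin[\delta,1-\delta]\}}\,\dd x\le C\gamma\theta,\qquad\int_{B_2}H\,\dd x\le C_\delta\theta.\label{blow2}
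\end{gather}

Let $\zeta\in C_c^\infty(-\frac12,\frac12)$ be nonnegative and equal to $1$ on $[-\frac14,\frac14]$. For $|y|<\frac12$ set $\rho_j(y)=\int\zeta(x_n)p(y,x_n)\,\dd x_n$. We claim that $\rho_j\to\theta$ in $L^1_\loc$. By \eqref{blow1},
\[
 A-\xi I+E=p\,(I-\nu\otimes\nu)+o(1),\qquad p=2\eps|\partial_nv|^2+o(1)\qquad\text{in }L^1(B_2).
\]
The second relation, \eqref{eigen} and Lemma~\ref{concentration} show that $(\rho_j)$ is equi-integrable. We insert the first relation into \eqref{stress} and integrate against $\zeta(x_n)$. For a cutoff function $\beta(y)$ this gives
\[
 \nabla'(\beta\rho_j)=\diver G_j+f_j ,
\]
where $G_j$ and $f_j$ are smooth and supported in a fixed ball, $G_j\to0$ in $L^1$, and $f_j$ is bounded in $L^1$. Thus $\beta\rho_j=\Delta^{-1}\diver\diver G_j+\Delta^{-1}\diver f_j$. The first term tends to zero in measure by the weak $(1,1)$ estimate for singular integrals, and the second is precompact in $L^1_\loc$. Together with the equi-integrability this proves the claim.

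By Chebyshev's inequality we can now choose a line $\{y=y_j\}$ such that $\rho_j(y_j)\to\theta$ and the following holds on its part $|x_n|<\frac12$. The bounds \eqref{blow2} hold for the line integrals, with larger constants. The line integrals of $|\xi|+\eps|\nabla'v|^2$ and of $p\,\one_{\{|x_n|>1/8\}}$ tend to zero. Denoting $\partial_n$ by a prime, we have in particular
\begin{equation}\label{line}
 \int_{-1/2}^{1/2}\bigl|\eps(v')^2-W(v)/\eps\bigr|\,\dd x_n\to0 ,
\end{equation}
and $v>1-\delta$ at $x_n=\pm\frac14$ for large $j$, by the Lipschitz bound.

Suppose that $v'=0$ at a point of $[-\frac14,\frac14]$ where $\delta\le v\le1-\delta$. On an interval of length $c\eps$ around it, with $c$ small, we have $\delta/2\le v\le1-\delta/2$. The bound on $H$ gives $|v'|\le C\sqrt c/\eps$ there, with $C=C(\delta,\theta)$. For small $c$ this interval contributes a fixed positive amount to \eqref{line}, which is impossible for large $j$. Hence $\{\delta<v<1-\delta\}\cap(-\frac14,\frac14)$ consists of intervals on which $v$ passes monotonically between $\delta$ and $1-\delta$. Their number $2m$ is even, because $v>1-\delta$ at both ends. By \eqref{line}, the line integral of $|p-2\sqrt{W(v)}\,|v'||$ tends to zero. Therefore
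\[
 \Bigl|\theta-4m\int_\delta^{1-\delta}\sqrt W\,\dd s\Bigr|\le C\gamma\theta+o(1).
\]
The numbers $m$ are bounded. Letting $j\to\infty$ and then $\gamma\to0$, we conclude from \ref{A1} that $\theta\in\N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We test the equation for $u_k$ with $\varphi u_k$. Since $\sqrt{a_k}\,u_k\to u$ in $L^2$, \eqref{weak} gives
\[
 \lim_{k\to\infty}\int_{\Om_T}\varphi e_k\,\dd x\,\dd t=-\int_{\Om_T}u\nabla u\cdot\nabla\varphi+\varphi u\dot u\,\dd x\,\dd t .
\]
The right hand side equals $\int\varphi|\nabla u|^2$ for all $\varphi$ exactly if \eqref{N} holds. This proves the equivalence. From now on we assume \eqref{N}. We choose a subsequence such that, for a.e.\ $t$, both $u_k(t)$ and $\sqrt{a_k}\nabla u_k(t)$ converge in $L^2_\loc(\Om)$.

By \eqref{energy} and \ref{A4}, the functions $t\mapsto\int\zeta(e_k+p_k)\,\dd x$ have bounded variation uniformly in $k$, for each $\zeta\in C^1_c(\Om)$. By Helly's theorem we may assume that $(e_k+p_k)(t)$ converges weakly* for every $t$. Hence $p_k(t)$ converges for a.e.\ $t$ to a measure $\mu_t$. By Fatou's lemma, for a.e.\ $t$ there is a subsequence satisfying \eqref{slice}. Propositions~\ref{rect} and \ref{integral} show that $\mu_t$ is integral. The lower bound in Proposition~\ref{compact} and the convergence of $e_k(t)$ give $\HH^{n-1}\llcorner S_{u(t)}\le\mu_t$. This proves 2.

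Fix $X\in C_c^1(\Om;\R^n)$ and a compact set $\Om'\subset\Om$, and let
\[
 r_k(t)=\int_{\Om'}|\xi_k|\,\dd x+\Bigl|\int A_k:\nabla X\,\dd x-\int\diver^{K_t}X\,\dd\mu_t\Bigr| .
\]
These functions are uniformly bounded. For each $\Lambda$ and a.e.\ $t$, Propositions~\ref{equi} and \ref{rect} show that $r_k(t)\to0$ along those $k$ for which $\int D_k(t)\,\dd x\le\Lambda$. For each $k$ the remaining times have measure at most $M/\Lambda$. Hence $r_k\to0$ in $L^1(0,T)$, which gives 1.

It follows that $2\eps|\nabla v_k|^2\overset{*}{\wto}\mu_t\otimes\dd t$. By the Cauchy-Schwarz inequality there are a subsequence and $h\in L^2(\mu_t\otimes\dd t)$ with
\begin{equation}\label{defh}
\begin{gathered}
 -2\eps\,\partial_tv_k\nabla v_k\overset{*}{\wto}h\,\mu_t\otimes\dd t,\\
 \int_{t_1}^{t_2}\!\!\int\varphi|h|^2\,\dd\mu_t\,\dd t\le\liminf_{k\to\infty}\int_{t_1}^{t_2}\!\!\int2\eps\varphi(\partial_tv_k)^2\,\dd x\,\dd t
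\end{gathered}
\end{equation}
for $\varphi\ge0$. Moreover, $a_k\partial_tu_k\nabla u_k\wto\dot u\nabla u$ locally, as a product of a weakly and a strongly convergent sequence. The functions $t\mapsto\|F_k(t)\|_{L^1}$ are bounded in $L^2(0,T)$, so $F_k$ does not concentrate at any time. Passing to the limit in \eqref{stress} gives \eqref{law}. Passing to the limit in \eqref{energy}, with \eqref{defh} and the lower semicontinuity of $\int\varphi a(\partial_tu)^2$, gives \eqref{brakke}. If $\mathcal E_t$ is defined as the limit of $(e_k+p_k)(t)$, this inequality holds for all $t_1<t_2$. It includes $t_1=0$ if the solutions are smooth up to that time.
\end{proof}

\section{Comparison with the $\BV$-Model}\label{comparison}

Without the fidelity term, the model of \cite{BelBre} is
\[
 G_\eps(u,v)=\int_\Om(\eta+v^2)|\nabla u|^2\,\dd x+\frac1{2\eps}\int_\Om(1-v)\,\dd x+\frac12|\D v|(\Om)
\]
for $v\in\BV(\Om;[0,1])$. It has the same $\Gamma$-limit as $\AT_\eps$. As it is convex in each variable, we call a pair \emph{critical} if it is minimal in each variable separately. For $\AT_\eps$ this is the usual notion. The next example shows that Corollary~\ref{critical} fails for $G_\eps$, even if the energies converge. Its sharp phase fields can pin an interface that is not in equilibrium.

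\begin{proposition}
Let $\Om=B_3\setminus\overline{B_1}$, $1<R<3$ and $0<\eta\ll\eps$. Prescribe $u=0$ on $\partial B_1$ and $u=1$ on $\partial B_3$. For small $\eps$ there are critical pairs $(u_\eps,v_\eps)$ of $G_\eps$ with $u_\eps\to u=\one_{\{|x|>R\}}$ in $L^1$ and $G_\eps(u_\eps,v_\eps)\to\MS(u)$.
\end{proposition}

\begin{proof}
Let $w=\sqrt{\eps\eta}$, so that $\eta\ll w\ll\eps$. For $s\in[w/4,w]$ let $v_\eps=s$ in the shell $S=\{R<|x|<R+w\}$ and $v_\eps=1$ elsewhere. The minimizer $u_\eps$ of $G_\eps(\cdot,v_\eps)$ is radial, and $a\,r^{n-1}u_\eps'$ is constant. As $s^2+\eta=o(w)$, we have $u_\eps'=(1+o(1))/w$ in $S$ and $u_\eps'=o(1)$ outside. The convergence of $u_\eps$ and of the energy follows.

Define $Z=z(r)x/|x|$ in $S$ by $z(R)=-1$ and $\diver Z=4s|\nabla u_\eps|^2-1/\eps$. Then $z$ is increasing and $z(R+w)=-1+4s/w+o(1)$. By continuity we can choose $s$ such that $z(R+w)=1$. Extend $Z$ to a Lipschitz field with compact support in $\Om$ and $|Z|\le1$, such that $|\diver Z|\le C$ outside $S$. Then $|\D v|(\Om)\ge-\int v\diver Z$ for all $v\in\BV(\Om;[0,1])$, with equality for $v_\eps$. Hence
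\[
 G_\eps(u_\eps,v)-G_\eps(u_\eps,v_\eps)\ge\int_\Om\Bigl(2v_\eps|\nabla u_\eps|^2-\frac1{2\eps}-\frac12\diver Z\Bigr)(v-v_\eps)\,\dd x .
\]
The first factor vanishes in $S$. Outside $S$ both factors are nonpositive for small $\eps$. Thus $v_\eps$ is minimal.
\end{proof}

\appendix
\section{Auxiliary statements}

\begin{lemma}\label{convex}
Let $O\subset B_1\subset\R^d$ be open. There is a convex function $g\in C^{1,1}(\R^d)$ with
\[
 0\le\nabla^2g\le I,\qquad\Delta g\ge1\text{ a.e.\ in }O,\qquad|\nabla g|\le C\LL^d(O)^{1/d}\text{ in }B_{3/2},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\delta=C_0\LL^d(O)^{1/d}$, with $C_0$ chosen below. We may assume $0<\delta\le1$, since otherwise $0$ or $|y|^2/2$ will do. Put $b(y)=\delta(|y|-2)$. Let $\mathcal G$ be the class of convex functions $g$ on $\R^d$ with
\[
 \nabla^2g\le I,\qquad g\ge b,\qquad\det\nabla^2g\le\one_O\quad\text{a.e.\ in }B_2 .
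\]
It contains $g_0=\frac12\delta^2+\frac12((|y|-2)^+)^2$.

Let $f\ge b$ be such that $f-|y|^2/2$ is concave, and let $G$ be the convex envelope of $f$. Then $G\ge b$. We also have $\nabla^2G\le I$, as one sees by translating all points $y_i$ in the formula
\[
 G(y)=\inf\Bigl\{\sum\lambda_if(y_i):\lambda_i\ge0,\ \sum\lambda_i=1,\ \sum\lambda_iy_i=y\Bigr\}
\]
by the same vector. Moreover, $\det\nabla^2G=0$ a.e.\ on $\{G<f\}$. Indeed, if $\nabla^2G(y)>0$ and $G(y)<f(y)$, then $f$ exceeds the tangent plane of $G$ at $y$ by a positive constant on all of $\R^d$, which is impossible. Finally, the Hessians of two $C^{1,1}$-functions agree a.e.\ on the set where the functions agree.

These facts show that the convex envelope of $\min\{g_1,g_2\}$ belongs to $\mathcal G$ if $g_1$ and $g_2$ do. Hence $g=\inf\mathcal G$ is the locally uniform limit of a decreasing sequence in $\mathcal G$. It belongs to $\mathcal G$ by the weak continuity of the Monge-Amp\`ere measure (see \cite[Chapter~1]{Gut}). Since $g\ge0$ on $\partial B_2$, Aleksandrov's maximum principle gives
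\[
 -\min_{\overline{B_2}}g\le C\Bigl(\int_{B_2}\det\nabla^2g\,\dd y\Bigr)^{1/d}\le C\LL^d(O)^{1/d}\le\frac\delta2
\]
for $C_0=2C$. Thus $g>b$ in $B_1$. As also $g\le g_0\le\delta/2$ in $B_2$, the gradient bound follows from the convexity.

Suppose that $g$ is twice differentiable at $y\in O$ and that all eigenvalues of $\nabla^2g(y)$ are less than $1$. Let
\[
 \ell(x)=g(y)+\nabla g(y)\cdot(x-y)+\tfrac12|x-y|^2-s .
\]
For a small ball $B_r(y)\subset O$ and small $s>0$ we have $\ell>g$ on $\partial B_r(y)$ and $\ell>b$ in $B_r(y)$. Let $f=\min\{g,\ell\}$ in this ball and $f=g$ outside. By the facts above, the convex envelope of $f$ belongs to $\mathcal G$. It is smaller than $g$ at $y$, a contradiction. Hence the largest eigenvalue of $\nabla^2g$ equals $1$ a.e.\ in $O$.
\end{proof}

\begin{lemma}\label{concentration}
Let $A_k,E_k$ be matrix fields and $F_k$ vector fields on $B_2\subset\R^n$ with $\diver(A_k+E_k)=-F_k$. Assume that $A_k$ is symmetric and positive semidefinite, that $A_k$ and $F_k$ are bounded in $L^1$, and that $(E_k)$ is precompact in $L^1$. Let $\pi$ be the orthogonal projection onto a subspace $L$ of dimension $d\ge1$, and put $\lambda_k=\min\{A_kz\cdot z:z\in L,\ |z|=1\}$. If $O_k\subset L\cap B_1$ are measurable sets with $\HH^d(O_k)\to0$, then
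\[
 \int_{B_1\cap\pi^{-1}(O_k)}\lambda_k\,\dd x\to0 .
\]
\end{lemma}

\begin{proof}
We may enlarge $O_k$ to a relatively open set. Let $g_k$ be the function of Lemma~\ref{convex} for $O_k$, composed with $\pi$. Take a nonnegative $\zeta\in C_c^\infty(B_{3/2})$ with $\zeta=1$ on $B_1$. The fields $X_k=\zeta\nabla g_k$ are uniformly Lipschitz continuous and tend to zero uniformly. Hence $\nabla X_k\overset{*}{\wto}0$ in $L^\infty$, and $\int E_k:\nabla X_k\to0$ by the precompactness. Testing the equation with $X_k$ gives
\[
 \int\zeta A_k:\nabla^2g_k\,\dd x=\int F_k\cdot X_k-E_k:\nabla X_k-A_k\nabla g_k\cdot\nabla\zeta\,\dd x\to0 .
\]
The assertion follows, since $A_k:\nabla^2g_k\ge\lambda_k\Delta g_k\ge\lambda_k\one_{\pi^{-1}(O_k)}$ almost everywhere.
\end{proof}

\begin{lemma}\label{modica}
Let $\Psi_k=(v_k,u_k)\colon B_{R_k}\to\Sigma_{\eta_k}$ be smooth maps with $R_k\to\infty$, $0\le v_k\le1$ and $|\dd\Psi_k|\le C$. Assume that $a_k|\nabla u_k|^2+|\sigma_k|^2\to0$ in $L^1_\loc(\R^n)$, with $\sigma_k$ as in Section~\ref{harmonic}. Then $(|\nabla v_k|^2-W(v_k))^+\to0$ in $L^1_\loc(\R^n)$.
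\end{lemma}

\begin{proof}
We may assume that $v_k\to v$ locally uniformly. We have
\[
 \Delta v_k=v_k|\nabla u_k|^2+\tfrac12W'(v_k)+o(1)\quad\text{in }L^2_\loc .
\]
Hence $v$ is a smooth solution of $\Delta v=\frac12W'(v)$ in $\{v>0\}$. Let $\zeta\in C_c^\infty(\R^n)$. We test the first equation with $\zeta v_k$, and the second with $\zeta(v-s)^+$, letting $s\to0$. This gives
\begin{equation}\label{strong}
 \lim_{k\to\infty}\int\zeta|\nabla v_k|^2\,\dd x=-\int v\nabla v\cdot\nabla\zeta+\tfrac12\zeta vW'(v)\,\dd x=\int\zeta|\nabla v|^2\,\dd x .
\end{equation}
Thus $\nabla v_k\to\nabla v$ in $L^2_\loc$. By \eqref{bochner}, the bounded function $q=|\nabla v|^2-W(v)$ satisfies $\Delta q\ge-C$ in $\R^n$. In particular, $\Delta q$ is a Radon measure and $q\in H^1_\loc$. We have to show that $q\le0$. Suppose that $\delta=\operatorname{ess\,sup}q>0$.

In $\{v>0\}$ we compute as in \cite{Mod} that
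\[
 \Delta q=2|\nabla^2v|^2-\tfrac12W'(v)^2,\qquad\nabla q=2\nabla^2v\,\nabla v-W'(v)\nabla v .
\]
Hence $\Delta q\ge-|W'(v)||\nabla q|/|\nabla v|$ where $\nabla v\ne0$. On $\{v=0\}$ we have $q=-W(0)<0$ almost everywhere. Altogether, $\Delta q\ge f$ in the sense of measures, for a bounded function $f$ with $f\ge-C_\delta|\nabla q|$ a.e.\ on $\{q>\delta/2\}$. Let $\beta$ be smooth, convex, zero on $(-\infty,\delta/2]$ and strictly increasing afterwards. Mollifying $q$ and passing to the limit, we obtain
\[
 \Delta\beta(q)\ge\beta'(q)f\ge-C_\delta|\nabla\beta(q)| .
\]
The weak Harnack inequality \cite[Theorem~8.18]{GilTru} therefore applies to $\beta(\delta)-\beta(q)\ge0$. It shows that $q(\cdot+x_j)\to\delta$ locally in measure, if the points $x_j$ are such that the essential supremum of $q$ over $B_1(x_j)$ tends to $\delta$.

A subsequence of $v(\cdot+x_j)$ converges locally uniformly to a function $\tilde v$, which solves the same equation in $\{\tilde v>0\}$. The gradients converge in $L^2_\loc$, because the second equality in \eqref{strong} holds for the translates and for $\tilde v$. Hence $|\nabla\tilde v|^2=W(\tilde v)+\delta$ almost everywhere, and $\tilde v\not\equiv0$. A gradient line of $\tilde v$ starting in $\{\tilde v>0\}$ stays in this set, and $\tilde v$ grows along it at a rate of at least $\delta$. This contradicts $\tilde v\le1$.
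\end{proof}

\end{document}
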